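\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\be}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\sVec}{\mathrm{sVec}}
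\newcommand{\sep}{\mathrm{sep}}

\begin{document}

\title{Lifting braided fusion categories to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every braided fusion category over an algebraically closed field of characteristic $p$ is the reduction of a braided fusion category in characteristic zero. The lifting theorem of Etingof, Nikshych and Ostrik requires the global dimension to be nonzero, which fails already for the Verlinde category $\Ver_p$, $p\ge5$. We also lift every finitely generated semisimple symmetric tensor category of moderate growth to a braided category. The proof has two main steps. One shows that a braided fusion category is generated by its M\"uger center and a canonical subcategory of nonzero dimension. The other shows that the braided deformation ring of a symmetric fusion category with invariantless Lie algebra is a finite flat complete intersection over the Witt vectors. No classification of Lie algebras in $\Ver_p$ is used. As an application, there are only finitely many braided fusion categories of any given rank in characteristic $p$.
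\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Fix an algebraically closed field $\kk$ of characteristic $p>0$. Deligne's theorem \cite{De2} fails over $\kk$ because of the Verlinde category $\Ver_p$ and its higher analogs. These categories replace supervector spaces as targets of fiber functors. For $\Ver_p$ this was proved for symmetric fusion categories in \cite{O}, for finite Frobenius exact categories in \cite{EO}, and for Frobenius exact categories of moderate growth in \cite{CEO1}. Arbitrary finite symmetric categories are treated in \cite{OA,CF}.

The category $\Ver_p$ itself comes from characteristic zero. It is the reduction of the fusion category of quantum $SL_2$ at a $p$-th root of unity, whose braiding becomes symmetric modulo $p$. We show that all symmetric fusion categories over $\kk$, and in fact all braided ones, arise by reduction.

Let $W$ be the ring of Witt vectors of $\kk$. A \emph{lifting} of a semisimple braided tensor category over $\kk$ is a braided deformation of it over the ring of integers of a finite extension of $W[1/p]$, see Subsection \ref{conv}. Its generic fiber is a semisimple braided tensor category in characteristic zero with the same fusion rules.

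\begin{theorem}\label{main}
(i) Every braided fusion category over $\kk$ has a lifting.

(ii) Every finitely generated semisimple symmetric tensor category of moderate growth over $\kk$ has a lifting as a braided category.
\end{theorem}

Call a fusion category \emph{separable} if its global dimension is nonzero. For separable categories, (i) is proved in \cite[Section 9]{ENO} by showing that the deformation cohomology vanishes, and the lifting is then unique and defined over $W$; see also \cite{E2}. In general the obstructions do not vanish. For instance, $\Ver_p$ with $p\ge5$ has no lifting over $W$, since its Grothendieck ring has no homomorphism to $W$.

Part (ii) applies to the category generated by any modular representation of a finite group in the semisimplification of its representation category. From (i) and its proof we deduce that there are finitely many braided fusion categories of each rank over $\kk$ (Corollary \ref{rank}).

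\subsection{}
The braided case is reduced to the symmetric one by a structure theorem. For a group scheme $\Gamma$ with a central element $z$ of order at most $2$, write $\Rep(\Gamma,z)$ for the category of representations on superspaces in which $z$ acts by parity.

\begin{theorem}\label{struct}
Let $\C$ be a braided fusion category over $\kk$ with M\"uger center $\E$. Then $\C$ has a largest separable fusion subcategory $\C_\sep$. The categories $\E$ and $\C_\sep$ generate $\C$, and $\E\cap\C_\sep\simeq\Rep(\Gamma,z)$ for a finite group $\Gamma$ of order prime to $p$.
\end{theorem}

The symmetric case reduces in turn to categories whose group scheme in $\Ver_p$ has an \emph{invariantless} Lie algebra, that is, one which does not contain $\be$.

\begin{theorem}\label{defo}
Let $p\ge5$, and let $\D$ be a symmetric fusion category with invariantless Lie algebra $\g$. Then the versal ring of braided deformations of $\D$ is a finite flat complete intersection over $W$.
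\end{theorem}

Here is the idea of the proof. First order deformations are invariant elements of $S^2\g$. Obstructions are controlled by the $S_p$-module $\Hom(\be,\g^{\ot p})$ modulo projectives, i.e., by the data from which the Frobenius functor of \cite{EO} is built. Semisimplicity of $\D$ forces a spectral sequence to converge to zero in positive degrees, and this shows that the deformation ring has at most as many relations as generators. On the other hand, Vafa's argument \cite{Va} shows that the ring is finite modulo $p$. So it is flat over $W$.

\subsection{}
This way of producing points in characteristic zero is borrowed from the deformation theory of Galois representations, see \cite{KW}. We rely on Venkatesh's theory of Harish-Chandra pairs \cite{Ve} and on the almost Koszul property of symmetric algebras in $\Ver_p$ \cite{E1}. The cohomology of linearly reductive Lie algebras in $\Ver_p$ is the subject of \cite{EH}. We need only low degrees, for which we include a proof (Lemma \ref{lie}) without claiming novelty. The Drinfeld center of $\Ver_p$, the basic example for Section \ref{braided}, is studied in \cite{GO}.

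A classification of semisimple symmetric categories in terms of Verlinde categories of algebraic groups was conjectured in \cite{CEO3}; for exotic simple Lie algebras in $\Ver_p$ see \cite{N}. Our argument is independent of any such classification. It does use the braiding essentially, and we do not settle the lifting problem for fusion categories without one.

\subsection{}
Section \ref{prelim} recalls the results we use. Section \ref{complex} describes the deformation complex, and Section \ref{invless} proves Theorem \ref{defo}. In Section \ref{symm} we lift symmetric categories. Theorems \ref{struct} and \ref{main}(i) are proved in Section \ref{braided}, and Section \ref{appl} contains applications.

\section{Preliminaries}\label{prelim}

\subsection{Conventions}\label{conv}
Our terminology is that of \cite{EGNO}. The multiplicity of $\be$ in an object $X$ of a semisimple category is denoted by $[X:\be]$. Identities between morphisms are sometimes written using elements.

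Let $\C$ be a semisimple braided tensor category over $\kk$, and $B$ a complete local noetherian $W$-algebra with residue field $\kk$. A \emph{deformation} of $\C$ over $B$ is a $B$-linear braided monoidal category whose objects are the finite direct sums of objects $X_i$ with $\Hom(X_i,X_j)=\delta_{ij}B$, together with an identification of its reduction with $\C$. Concretely, it is a solution over $B$ of the pentagon and hexagon equations which reduces to the given one. It is automatically rigid. A \emph{lifting} is a deformation over the ring of integers $\OO$ of a finite extension of $W[1/p]$. We enlarge $\OO$ whenever convenient.

We will use the following facts, valid in any characteristic.

\begin{enumerate}
\item[(F1)] The image of a fusion category under a surjective tensor functor to a finite tensor category is semisimple (\cite[Theorem 6.1.16]{EGNO}).
\item[(F2)] A fusion category $\C$ is separable if and only if its Drinfeld center $\Z(\C)$ is semisimple (\cite{BV}, \cite[Sections 2.5, 2.6]{DSS}). A separable braided fusion category has a unique deformation over every $B$ (\cite[Section 9]{ENO}).
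\item[(F3)] For a fusion category $\C$, every tensor subcategory of $\Z(\C)$ equals its double centralizer (\cite[Section 4]{Sh}).
\item[(F4)] An exact algebra in a tensor subcategory of a finite tensor category is exact in the whole category (\cite[Appendix B]{EO}).
\end{enumerate}

\subsection{Group schemes in $\Ver_p$}\label{groups}
The simple objects of $\Ver_p$ are denoted by $L_1=\be,\dots,L_{p-1}$. For odd $p$ we have $\Ver_p=\Ver_p^+\boxtimes\sVec$, and $\Ver_p^+$ has no nontrivial gradings.

Let $\E$ be a finitely generated semisimple symmetric tensor category of moderate growth. By \cite{O,CEO1} there is a fiber functor $\omega:\E\to\Ver_p$. The coend
$$
\mathbf L_\E=\bigoplus_{V\in\Irr\E}V^*\ot V
$$
is a commutative Hopf algebra. Its spectrum is the fundamental group $\pi(\E)$. This group acts canonically on all objects of $\E$, and its canonical action on its Lie algebra is the adjoint one \cite[Section 8]{De1}. We call $\Lie\pi(\E)$ the Lie algebra of $\E$. An object $Z\in\E$ is \emph{invariantless} if $\Hom(\be,\omega Z)=0$.

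The group scheme $G=\omega\pi(\E)$ is of finite type and comes with a homomorphism $\epsilon:\pi(\Ver_p)\to G$. We have $\E=\Rep(G,\epsilon)$, the category of representations which restrict to the canonical action of $\pi(\Ver_p)$. A quotient $G'$ of $G$ gives a subcategory $\Rep(G',\epsilon)$, and $O(G')$ is the sum of the $\omega(V^*\ot V)$ over the simple objects $V$ of that subcategory \cite[Section 4]{CEO2}.

A group scheme is \emph{linearly reductive} if its representations in $\Ver_p$ are semisimple, or equivalently if $\be$ is a direct summand of its regular representation. So $G$ is linearly reductive. This property passes to quotients, and to those subgroups $H$ for which $O(G)$ is an injective $H$-module, such as the identity component $G^\circ$.

\begin{theorem}[\cite{Ve}]\label{HC}
Let $p\ge5$. For an affine group scheme $G$ of finite type in $\Ver_p$, let $G_0$ be its largest ordinary subgroup scheme, and write $\Lie G=\Lie G_0\oplus\n$ with $\n$ invariantless. The functor $G\mapsto(G_0,\Lie G)$ is an equivalence with the category of Harish-Chandra pairs. Moreover, $O(G)\cong O(G_0)\ot S\n^*$ as $O(G_0)$-comodule algebras.
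\end{theorem}

Here a Harish-Chandra pair consists of an ordinary group scheme $G_0$ of finite type and a Lie algebra with trivial isotypic part $\Lie G_0$, on which $G_0$ acts by automorphisms compatibly with the adjoint actions.

\subsection{Homology of symmetric algebras}
Let $p\ge5$, let $\D$ be a symmetric fusion category, and let $Z\in\D$ be invariantless. Put $T_n(Z)=\Tor_n^{SZ}(\be,\be)\in\D$. This object is graded by the degree in $Z$, which we call the \emph{weight}. For $n\le4$ its part of weight $n$ is $\wedge^nZ$. Let $Y(Z)$ be the part of $T_4(Z)$ of weight $p$.

\begin{lemma}\label{tor}
(i) If $\omega Z=\bigoplus_iL_{m_i}$, then
$$
\omega T_\bullet(Z)\cong\bigotimes_i\Bigl(\bigoplus_{a=0}^{m_i}\wedge^aL_{m_i}\ot\bigoplus_{j\ge0}\delta_{m_i}^{\ot j}\Bigr).
$$
Here $\wedge^aL_m$ has degree and weight $a$, and $\delta_m$ is an invertible object of degree $m+1$ and weight $p$.

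(ii) $[Y(Z):\be]=[Y(Z^*):\be]$.
\end{lemma}

\begin{proof}
(i) This is the almost Koszul property from \cite{E1}; we recall the argument. By the K\"unneth formula it suffices to treat $L_m$, $m\ge2$. The top symmetric power of $L_m$ is $S^{p-m}L_m$, its top exterior power of degree less than $p$ is $\wedge^mL_m$, and both are invertible. The Koszul complex with terms $SL_m\ot\wedge^aL_m$, $0\le a\le m$, is exact in weights $1,\dots,p-1$ by the usual homotopy. Its only term of larger weight is $\delta_m=S^{p-m}L_m\ot\wedge^mL_m$. Splicing copies of this complex gives a minimal free resolution of $\be$.

(ii) The weight $p$ part of the normalized bar complex of $SZ$ is $(M_\bullet\ot Z^{\ot p})_{S_p}$, where $M_j$ is the permutation module on ordered partitions of $\{1,\dots,p\}$ into $j$ blocks. The complex $M_\bullet$ is the augmented chain complex of the Coxeter sphere, so it is exact in degrees $j<p$. Also $M_1=\kk$, and $M_j$ is projective for $j\ge2$. Since $p>4$, we get
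$$
[Y(Z):\be]=\dim H_2(S_p,M),\qquad M:=\Hom_\D(\be,Z^{\ot p}).
$$
The $S_p$-module $M$ is a direct summand of $\Hom(\be,(\omega Z)^{\ot p})$. The latter is the sum of the modules $\Hom(\be,L_{m_i}^{\ot p})$ and of modules induced from proper Young subgroups. By \cite[Lemma 9.2]{EO}, it is therefore a direct sum of simple and projective $S_p$-modules. These are all self-dual, so $M\cong M^*$. Replacing $Z$ by $Z^*$ replaces $M$ by $M^*$, and the claim follows.
\end{proof}

\section{The deformation complex}\label{complex}

Let $\D$ be a symmetric fusion category and $\mathbf L=\mathbf L_\D$, regarded as a commutative algebra augmented by the counit. Its normalized bar complex $\mathsf B\mathbf L$ is a commutative dg algebra under the shuffle product, so we may form $\mathsf B^2\mathbf L=\mathsf B(\mathsf B\mathbf L)$. This complex has one summand $(\mathbf L^+)^{\ot(n_1+\dots+n_r)}$ in degree $\sum_i(n_i+1)$ for each sequence $(n_1,\dots,n_r)$ of positive integers, where $\mathbf L^+$ is the augmentation ideal. Set
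$$
H^n_{\rm br}(\D)=\Hom(H_n(\mathsf B^2\mathbf L),\be).
$$
If $\D$ is the category of vector spaces graded by an abelian group $\Pi$, then $\mathbf L=\kk\Pi$ and $\mathsf B^2\mathbf L$ is the Eilenberg--Mac Lane complex of $K(\Pi,2)$, see \cite{EM,JS}. The following lemma is the standard extension of that case, cf.\ \cite{Y}.

\begin{lemma}\label{hull}
The first order deformations of $\D$ are classified by $H^4_{\rm br}(\D)$. There is a versal deformation with this tangent space, over a ring
$$
R_\D=W[[t_1,\dots,t_a]]/(f_1,\dots,f_b),
$$
where $a=\dim H^4_{\rm br}(\D)$ and $b\le\dim H^5_{\rm br}(\D)$.
\end{lemma}

\begin{proof}
The natural endomorphisms of $X_1\ot\dots\ot X_n$ form the space $\Hom(\mathbf L^{\ot n},\be)$. Substituting a tensor product for a variable corresponds to the multiplication of $\mathbf L$, and tensoring with an identity morphism corresponds to the counit. Thus a first order change of the associator and the braiding is a cochain of degree $4$, with components of types $(3)$ and $(1,1)$. The linearized pentagon and hexagon equations are the components of its differential, of types $(4)$, $(2,1)$, $(1,2)$. Changes of the tensor structure on the identity functor give the coboundaries.

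Let $B'\to B$ be a surjection of Artin local $W$-algebras whose kernel $I$ is killed by the maximal ideal. Given a deformation over $B$, lift its associator and braiding arbitrarily to $B'$, keeping the unit normalized. The failure of the three equations is a cochain of degree $5$ with coefficients in $I$. It is a cocycle. Indeed, the summands of degree $6$, of types $(5)$, $(3,1)$, $(2,2)$, $(1,3)$, $(1,1,1)$, are the coherence polytopes of a braided monoidal $2$-category \cite{BN}. Their faces are pentagons, hexagons and naturality squares, and the defects of the faces of each polytope add up to zero. Changing the lifts adds an arbitrary coboundary. So the deformation extends to $B'$ exactly when a class in $H^5_{\rm br}(\D)\ot I$ vanishes, and this class is functorial.

Finally, the deformation functor is the quotient of the formal scheme of solutions by a smooth formal group. Hence it has a hull \cite{Sc}, and the obstruction space bounds the number of relations.
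\end{proof}

Let $A$ be the local factor of $\mathbf L$ at the counit, so that $\Spec A=\pi(\D)^\circ$. The projection $\mathbf L\to A$ induces a quasi-isomorphism of bar complexes, hence of double bar complexes. Therefore $H^\bullet_{\rm br}(\D)$ depends only on the algebra $A$.

\begin{example}\label{etale}
If $\D=\Rep(\Gamma,z)$ with $\Gamma$ a finite group of order prime to $p$, then $A=\be$. Thus $R_\D=W$, and every lifting of $\D$ is the obvious symmetric one.
\end{example}

\section{Categories with invariantless Lie algebra}\label{invless}

In this section $p\ge5$ and $\D$ is a symmetric fusion category.

\subsection{Lie algebra homology}
Let $N=\Spec A$ be a finite connected group scheme in $\D$. Assume that $\g=\Lie N$ is invariantless and that $\omega N$ is linearly reductive. A splitting of $A^+\to A^+/(A^+)^2=\g^*$ gives a surjection of algebras
\begin{equation}\label{free}
S\g^*\to A,
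\end{equation}
which is an isomorphism by Theorem \ref{HC}. Let $U=A^*$, with the filtration dual to the powers of $A^+$. Each $SL_m$ with $m\ge2$ lives in degrees less than $p$, so $\operatorname{gr}U=(S\g^*)^*$ is isomorphic to $S\g$. In particular, $\g$ generates $U$.

For $n\le3$, let $H_n(\g,M)\in\D$ be the homology of the Chevalley--Eilenberg complex $\wedge^\bullet\g\ot M$.

\begin{lemma}\label{lie}
(i) $H_1(\g,M)=H_2(\g,M)=0$ for every $N$-module $M$ in $\D$.

(ii) Every $\g$-invariant morphism from $\wedge^2\g$ to a trivial $\g$-module is zero.

(iii) $\omega\g$ does not contain $L_2$, and $Y(\g)$ is a subquotient of $\wedge^3\g$.
\end{lemma}

\begin{proof}
The filtration of $U$ gives a spectral sequence
$$
E^1_n=T_n(\g)\ot M\ \Longrightarrow\ \Tor_n^U(\be,M),
$$
in which $d^r$ lowers the degree by $1$ and the weight by $r$. On the terms $\wedge^n\g\ot M$, $n\le4$, the map $d^1$ is the Chevalley--Eilenberg differential. By linear reductivity, the limit vanishes for $n>0$.

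By Lemma \ref{tor}(i), $T_2(\g)=\wedge^2\g$. So $H_1(\g,M)$ survives to $E^\infty$ and hence vanishes. In particular, $\g=[\g,\g]$.

If $\beta$ is an invariant skew pairing, then
$$
\beta([x,y],z)=\beta(x,[y,z])=-\beta([y,z],x).
$$
Applying this three times gives $\beta([x,y],z)=0$, so $\beta=0$. This proves (ii). Now $H_2(\g,\be)$ is a subquotient of $\wedge^2\g$ on which $\g$ acts trivially. By complete reducibility it is a quotient, so $H_2(\g,\be)=0$.

Let $Q$ be the weight $p$ part of $T_3(\g)$. Then $\omega Q$ is a sum of copies of $\delta_2$, one for each copy of $L_2$ in $\omega\g$. The part of $\omega T_4(\g)$ of weight greater than $p$ is $\omega Q\ot\omega\g$. It does not contain $\delta_2$, because $\g$ is invariantless. So for $M=\be$ no differential hits $Q$. The only possible target of a differential from $Q$ is $H_2(\g,\be)=0$. Hence $Q=0$, that is, $\omega\g$ does not contain $L_2$.

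It follows that $T_3(\g)=\wedge^3\g$. So $H_2(\g,M)$ survives to $E^\infty$ for every $M$, which completes the proof of (i).

Similarly, $\omega Y(\g)$ is a sum of copies of $\delta_3$. The part of $\omega T_5(\g)$ of weight greater than $p$ is $\omega Y(\g)\ot\omega\g$, which does not contain $\delta_3$. So for $M=\be$ no differential hits $Y(\g)$. Therefore $d^{p-3}$ embeds $Y(\g)$ into $H_3(\g,\be)$.
\end{proof}

\subsection{Generators and relations}
Assume now that the Lie algebra $\g$ of $\D$ is invariantless, and take $N=\pi(\D)^\circ$. Then every morphism in $\D$ between tensor products of $\g$ and $\g^*$ is $\g$-invariant.

\begin{proposition}\label{count}
(i) $H^4_{\rm br}(\D)\cong\Hom(S^2\g^*,\be)$, and a nontrivial first order deformation of $\D$ is never symmetric.

(ii) $\dim H^5_{\rm br}(\D)\le\dim H^4_{\rm br}(\D)$.
\end{proposition}

\begin{proof}
Put $X=\g^*$. By \eqref{free} we have to compute the homology of $\mathsf B^2SX$, which is graded by weight.

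Its part of weight $w\le4$ has the form $(K_w\ot X^{\ot w})_{S_w}$, where $K_w$ is a complex of $S_w$-modules independent of $X$ and $\D$. Since $w<p$, its homology is determined by the case of a vector space $V$. There $\mathsf BSV$ is quasi-isomorphic as a dg algebra to the exterior algebra on $V$ in degree $1$. So $H_\bullet(\mathsf B^2SV)$ is the divided power algebra on $V$ in degree $2$. Thus the weights $w\le4$ contribute $S^2X$ to $H_4$ and nothing to $H_5$.

For the weights $w\ge5$, use the spectral sequence which starts from the bar complex of the algebra $T_\bullet(X)$. The object $\omega X\cong\omega\g$ does not contain $L_2$. By Lemma \ref{tor}(i), the only term of weight at least $5$ and total degree at most $5$ is then $Y(X)$, in degree $5$. Hence $H_4(\mathsf B^2SX)=S^2X$, and $H_5(\mathsf B^2SX)$ is a subquotient of $Y(X)$.

The homology $S^2X$ is represented by the symmetric tensors in $X\ot X$, inside the summand of type $(1,1)$. So the class of a cocycle is determined by the symmetrization of its $(1,1)$-component. This symmetrization is the first order term of the double braiding, which proves (i).

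By Lemmas \ref{tor}(ii) and \ref{lie}(iii),
$$
\dim H^5_{\rm br}(\D)\le[Y(\g^*):\be]=[Y(\g):\be]\le[\wedge^3\g:\be].
$$
Let $\varphi:\wedge^3\g\to\be$ be a morphism. It is $\g$-invariant, hence closed, so $(x,y)\mapsto\varphi(x,y,-)$ is a $2$-cocycle with values in $\g^*$. By Lemma \ref{lie}(i) for $M=\g$, it is the coboundary of a morphism $\beta:\g\to\g^*$. As $\beta$ is invariant, this means that $\varphi(x,y,z)=\beta([x,y],z)$. By Lemma \ref{lie}(ii), the pairing $\beta$ is symmetric. Therefore
$$
[\wedge^3\g:\be]\le[S^2\g:\be]=[S^2\g^*:\be]=\dim H^4_{\rm br}(\D).\qedhere
$$
\end{proof}

\subsection{Rigidity in characteristic $p$}

\begin{lemma}\label{vafa}
Every deformation of $\D$ over $\kk[[s]]$ is symmetric.
\end{lemma}

\begin{proof}
We follow \cite{Va}. In a rigid braided category the Drinfeld isomorphism gives a natural automorphism $\vartheta$ of the identity functor with
$$
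\vartheta_{X\ot Y}=(c_{Y,X}c_{X,Y})^2(\vartheta_X\ot\vartheta_Y),\qquad\vartheta_{X^*}=\vartheta_X^*.
$$
In a ribbon category it is the square of the twist, and in a symmetric category it is the identity. So in our deformation $\vartheta_X\in1+s\kk[[s]]$ for every simple $X$.

Let $d\ge1$ be the rank of $\Hom(X,X\ot X^*\ot X)$. The full twist on three strands is the product of the three standard generators of the pure braid group. Taking squares of determinants on this module, we obtain
$$
\vartheta_X^{4d}=\vartheta_{Z_1}\cdots\vartheta_{Z_{3d}},
$$
where the $Z_i$ are the simple objects occurring as intermediate channels for the three pairs of strands.

Let $\lambda:1+s\kk[[s]]\to\mathbb Q$ be a homomorphism, and choose $X$ with $|\lambda(\vartheta_X)|$ maximal. Then $4d|\lambda(\vartheta_X)|\le3d|\lambda(\vartheta_X)|$, so $\lambda$ kills all $\vartheta_X$. The group $1+s\kk[[s]]$ is torsion free, so $\vartheta=1$. Hence the double braiding has square $1$. It is congruent to $1$ modulo $s$ and $p$ is odd, so it equals $1$.
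\end{proof}

\subsection{Proof of Theorem \ref{defo}}
Suppose that $R_\D/p$ has positive dimension. Normalizing a one-dimensional quotient domain, we get a local homomorphism $R_\D\to\kk[[s]]$ which does not factor through $\kk$. Let $s^m$ generate the ideal generated by the image of the maximal ideal. Modulo $s^{m+1}$ the homomorphism takes values in $\kk\oplus\kk s^m$, and so defines a nonzero tangent vector. By Proposition \ref{count}(i), the corresponding deformation over $\kk[[s]]$ is not symmetric. This contradicts Lemma \ref{vafa}.

Thus $R_\D/p$ is artinian. In the presentation of Lemma \ref{hull} we have $b\le a$ by Proposition \ref{count}(ii). It follows that $b=a$, and that $f_1,\dots,f_a,p$ is a system of parameters in $W[[t_1,\dots,t_a]]$, hence a regular sequence. So $R_\D$ is a complete intersection, finite and free over $W$. \qed

\begin{corollary}\label{lift1}
A symmetric fusion category with invariantless Lie algebra has a lifting.
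\end{corollary}

\begin{proof}
The algebra $R_\D[1/p]$ is nonzero and finite over $W[1/p]$. Any of its residue fields gives a local homomorphism $R_\D\to\OO$.
\end{proof}

\section{Lifting symmetric categories}\label{symm}

\subsection{Gluing}

\begin{lemma}\label{glue}
Let $\C$ be a semisimple braided tensor category generated by tensor subcategories $\C_1,\C_2$ which centralize each other. Assume that $\C_0=\C_1\cap\C_2$ is $\Rep(\Gamma,z)$ for a finite group $\Gamma$ of order prime to $p$. If $\C_1$ and $\C_2$ have liftings, then so does $\C$.
\end{lemma}

\begin{proof}
Put $\B=\C_1\boxtimes\C_2$ and $\B_0=\C_0\boxtimes\C_0$. Then $\B_0$ lies in the M\"uger center of $\B$. The tensor product is a surjective braided tensor functor $F:\B\to\C$, and
$$
\Hom_\C(FX,FY)=\Hom_\B(X,Y\ot R),\qquad R=\bigoplus_{V\in\Irr\C_0}V^*\boxtimes V.
$$
Here $R$ is the canonical commutative algebra of $\C_0$, the algebra of functions on $\Gamma$. So $\C$ is the Karoubian envelope of the braided category of free $R$-modules in $\B$.

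Let $\widetilde\B$ be the product of liftings of $\C_1$ and $\C_2$ over $\OO$. By Example \ref{etale}, its subcategory $\widetilde\B_0$ is the obvious lifting of $\B_0$. So $R$ lifts to a commutative algebra $\widetilde R\in\widetilde\B_0$.

We claim that $\widetilde\B_0$ centralizes every $X\in\widetilde\B$. Let $\varpi$ be a uniformizer of $\OO$. Suppose that for some $n\ge1$ the double braiding on $V\ot X$ is $1+\varpi^n\gamma_V$ for all $V\in\widetilde\B_0$; this holds for $n=1$. The reduction of $\gamma_V$ is natural in $V$, so it defines a morphism $\mathbf L_{\B_0}\ot X\to X$ in $\B$. By the hexagon axiom, this morphism is a derivation of $\mathbf L_{\B_0}$ at the counit. It vanishes because $\pi(\B_0)$ is \'etale. The claim follows by induction on $n$.

Hence the free $\widetilde R$-modules in $\widetilde\B$ form a braided category. Its morphism modules are free over $\OO$ and reduce to those of free $R$-modules. In particular, its endomorphism algebras reduce to products of matrix algebras, so they are products of matrix algebras over $\OO$. Its Karoubian envelope is therefore a lifting of $\C$.
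\end{proof}

\subsection{Connected linearly reductive group schemes}

\begin{proposition}\label{product}
Let $p\ge5$, and let $H$ be a connected linearly reductive group scheme of finite type in $\Ver_p$. Then $H=T\times H_1$, where $T=H_0$ is diagonalizable and $\Lie H_1$ is invariantless.
\end{proposition}

\begin{proof}
By Theorem \ref{HC}, $O(H)$ is injective over $T=H_0$. So $T$ is linearly reductive and connected, hence diagonalizable by Nagata's theorem. Write $\mathfrak h=\Lie H=\Lie T\oplus\n$.

Let $\lambda:\mathfrak h\to\be$ be a morphism. Equip $\mathfrak h\oplus\be$ with the bracket
$$
[(x,a),(y,b)]=([x,y],\lambda[x,y]).
$$
This Lie algebra is isomorphic to $\mathfrak h\times\be$, and together with $T\times\mathbb G_a$ it forms a Harish-Chandra pair. The corresponding group scheme $\widehat H$ is a central extension of $H$ by $\mathbb G_a$, which is trivial as a torsor by Theorem \ref{HC}. Since $H^2(H,\be)=0$, there is a homomorphism $f:\widehat H\to\mathbb G_a$ which is the identity on $\mathbb G_a$.

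The differential of $f$ vanishes on $\Lie T$, since $T$ is diagonalizable, and on $\n$, since $\n$ is invariantless. It also vanishes on commutators. Hence $\lambda[x,y]=0$. As $\lambda$ was arbitrary, $[\mathfrak h,\mathfrak h]\subset\n$.

So $\n$ is an ideal, and $H=T\ltimes H_1$, where $H_1$ corresponds to the pair $(1,\n)$. Then $O(H)$ is injective over $H_1$, so $H_1$ is linearly reductive. By Lemma \ref{lie}(i) for $\D=\Ver_p$ and $M=\n^*$, every derivation $\n\to\n$ comes from $\Hom(\be,\n)=0$. So the ordinary group scheme of automorphisms of $\n$ is \'etale, and the connected group scheme $T$ acts trivially on $\n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(ii)}\label{proofsymm}
Write the given category as $\E=\Rep(G,\epsilon)$, as in Subsection \ref{groups}.

Suppose first that $G$ is an ordinary group scheme. By Nagata's theorem, it is an extension of a finite group $\Gamma$ of order prime to $p$ by a connected diagonalizable group scheme $T$. Since $\Ver_p^+$ has no nontrivial gradings, its fundamental group is connected and has no nontrivial homomorphism to $T$. So $\E=\Rep(G,z)$ for a central element $z$. The extension is given by a $2$-cocycle on $\Gamma$ with values in $T(\kk)$. Teichm\"uller representatives lift this cocycle and $z$ to $W$. The representations of the resulting linearly reductive group scheme over $W$ form a lifting of $\E$.

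This covers $p=2$. It also covers $p=3$, because a linearly reductive supergroup scheme in odd characteristic is purely even \cite{Ma}.

Let $p\ge5$, and write $G^\circ=T\times H_1$ as in Proposition \ref{product}. Both factors are normal in $G$. Put
$$
\E_0=\Rep(G/H_1,\epsilon),\qquad\E_1=\Rep(G/T,\epsilon).
$$
The group scheme $G/H_1\cong G_0$ is ordinary, so $\E_0$ has a lifting. The group scheme $G/T$ is finite with invariantless Lie algebra, so $\E_1$ has a lifting by Corollary \ref{lift1}. The algebras $O(G/H_1)$ and $O(G/T)$ generate $O(G)$, so $\E_0$ and $\E_1$ generate $\E$. Finally, $\E_0\cap\E_1=\Rep(\Gamma,z)$ with $\Gamma=G/G^\circ$. Now Lemma \ref{glue} applies. \qed

\section{Braided fusion categories}\label{braided}

\subsection{Extending the action of the fundamental group}
Let $\C$ be a braided fusion category with M\"uger center $\E$. We recall some properties of the coend $\mathbf L_\C=\bigoplus_{X\in\Irr\C}X^*\ot X$, see \cite{Mj,Sh}. It is a Hopf algebra in $\C$ which coacts on all objects, naturally and compatibly with tensor products. It contains $\mathbf L_\E$ as a central Hopf subalgebra. The category of $\mathbf L_\C$-modules in $\C$ is equivalent to $\Z(\C)$. Under this equivalence, the centralizer $\E'$ of $\E$ in $\Z(\C)$ consists of the modules killed by $\mathbf L_\E^+$.

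Let $A$ be the local factor of $\mathbf L_\E$ at the counit. Let $I=\mathbf L_\C^+$, and put $\widehat A=\mathbf L_\C/I^n$ for $n\gg0$. This is a quotient Hopf algebra of $\mathbf L_\C$, and the map $\mathbf L_\E\to\widehat A$ factors through $A$.

\begin{proposition}\label{extend}
The map $A\to\widehat A$ is an isomorphism. Moreover, $\C$ is separable if and only if $A=\be$.
\end{proposition}

\begin{proof}
We first show that $\E'$ is semisimple. The subcategories $\C$ and $\C^{\rm rev}$ of $\Z(\C)$ are the centralizers of each other, and their intersection is $\E$. So the image of $\C\boxtimes\C^{\rm rev}\to\Z(\C)$ has centralizer $\E$. By (F3) this image is $\E'$, which is thus semisimple by (F1).

Next, $\mathbf L_\C$ is a projective $\mathbf L_\E$-module. Indeed, the inclusion $\mathbf L_\E\subset\mathbf L_\C$ is the image, under the tensor product functor, of the inclusion of canonical algebras
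$$
\bigoplus_{V\in\Irr\E}V^*\boxtimes V\ \subset\bigoplus_{X\in\Irr\C}X^*\boxtimes X.
$$
The smaller algebra is exact in $\E\boxtimes\E$, as its category of modules is $\E$. By (F4) it is exact in the fusion category $\C\boxtimes\C^{\rm rev}$. So every module over it is a direct summand of a free one.

Let $P$ be the projective cover of $\be$ in $\Z(\C)$. Its largest quotient lying in $\E'$ is $P/\mathbf L_\E^+P$. This quotient is semisimple, so it equals $\be$. As $P$ is indecomposable and $\mathbf L_\E$ is central, $\mathbf L_\E$ acts on $P$ through $A$. By the previous paragraph, $P$ is projective over the local algebra $A$. Hence $P\cong A$ as an $A$-module. In particular, $\be$ is projective in $\Z(\C)$ if and only if $A=\be$, which gives the last statement by (F2).

We have $IP\subset A^+P$, so $I^nP\subset(A^+)^nP=0$ for large $n$. Thus $P$ is an $\widehat A$-module on which $A$ acts faithfully, and $A\to\widehat A$ is injective.

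Finally, the module $\widehat A/A^+\widehat A$ lies in $\E'$, so it is semisimple. The ideal $I$ acts on it nilpotently, hence by zero. So this module is $\be$, and $A\to\widehat A$ is surjective by Nakayama's lemma.
\end{proof}

Consequently, the canonical action of $N=\pi(\E)^\circ=\Spec A$ on the objects of $\E$ extends to all objects of $\C$, naturally and compatibly with tensor products.

\subsection{Proof of Theorem \ref{struct}}
Let $\C_\sep$ be the full subcategory of objects on which $N$ acts trivially. It is a fusion subcategory. If $\E=\Rep(G,\epsilon)$, then $\E\cap\C_\sep=\Rep(\Gamma,z)$, where $\Gamma=G/G^\circ$ has order prime to $p$.

Let $X\in\C$ be simple. The coaction embeds $X$ into $(X\ot A)^N$, where $N$ acts on $A$ by translations. This $N$-module $A$ is a direct summand of $\mathbf L_\E=\bigoplus V^*\ot V$, with $N$ acting only on the factors $V^*$. So $M=(X\ot V^*)^N$ is nonzero for some $V\in\E$. By naturality of the action, $M\in\C_\sep$. The inclusion of $M$ gives a nonzero morphism $M\ot V\to X$. Hence $\E$ and $\C_\sep$ generate $\C$.

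It follows that the M\"uger center of $\C_\sep$ is $\E\cap\C_\sep$, whose fundamental group is \'etale. By Proposition \ref{extend} applied to $\C_\sep$, this category is separable.

Conversely, let $\C_1\subset\C$ be a separable fusion subcategory. Proposition \ref{extend} for $\C_1$ shows that the ideal $\mathbf L_{\C_1}^+$ equals its square. So it maps to zero in $\widehat A$, which means that $\C_1\subset\C_\sep$. \qed

\subsection{Proof of Theorem \ref{main}(i)}
The category $\E$ has a lifting by Theorem \ref{main}(ii), and $\C_\sep$ has one by (F2). By Theorem \ref{struct}, these two subcategories satisfy the assumptions of Lemma \ref{glue}. So $\C$ has a lifting. \qed

\section{Applications}\label{appl}

By Theorem \ref{main}, any restriction on the fusion rules of braided fusion categories in characteristic zero holds over $\kk$. The proof also controls the number of categories with given fusion rules.

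\begin{corollary}\label{rank}
For each $r$, there are finitely many braided fusion categories over $\kk$ with $r$ simple objects, up to braided equivalence.
\end{corollary}

\begin{proof}
In characteristic zero this is proved in \cite{JMNR}. By Theorem \ref{main}(i), only finitely many fusion rings of rank at most $r$ occur over $\kk$.

By Theorem \ref{struct} and Subsection \ref{proofsymm}, a braided fusion category is obtained from its subcategories $\E_0$, $\E_1$, $\C_\sep$ by two gluings as in Lemma \ref{glue}; for $p=2,3$ only $\E_0=\E$ and $\C_\sep$ occur. The result of a gluing is determined by the two pieces and an equivalence between their subcategories $\Rep(\Gamma,z)$, for which there are finitely many choices. So it suffices to show that there are finitely many pieces of each kind with a given fusion ring.

For $\E_0$ this is clear, since it is the category $\Rep(T\rtimes\Gamma,z)$ for a finite group scheme of bounded order. For the other two kinds, every deformation over $\kk[[s]]$ is trivial modulo each power of $s$, by Theorem \ref{defo} and (F2). Consider the variety of solutions of the pentagon and hexagon equations, with the action of the gauge group. The orbit of such a category is locally closed, and it contains all truncations of any formal arc centered on it. So it contains the arc, and is therefore open. A variety has only finitely many disjoint nonempty open subsets.
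\end{proof}

Finally, the symmetric categories which are furthest from Deligne's theorem lift to categories which are furthest from being symmetric.

\begin{corollary}
Let $\E$ be a symmetric fusion category over $\kk$ with no nontrivial super-Tannakian subcategory. Then $\E$ is the reduction of a nondegenerate braided fusion category in characteristic zero.
\end{corollary}

\begin{proof}
For $p=2,3$ the category $\E$ is trivial, so let $p\ge5$. Take any lifting of $\E$. By \cite{De2}, the objects in the M\"uger center of its generic fiber have integer Frobenius--Perron dimensions. So do the objects of the corresponding fusion subcategory of $\E$. The Frobenius--Perron dimensions of $L_1,L_3,\dots,L_{p-2}$ are linearly independent over $\mathbb Q$, so $\omega$ maps this subcategory to $\sVec$. Hence it is trivial.
\end{proof}

\end{document}
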